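\documentclass[final,3p,times]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,bm}
\biboptions{sort&compress}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\Ex}{\mathbb E}

\begin{document}
\begin{frontmatter}

\title{Polynomial Warm-up of the $O(3)$ Classical Heisenberg Model\\ in Low-Temperature Multipath Metropolis Simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of lattice sweeps needed in a multipath Metropolis simulation of the three-dimensional Heisenberg ferromagnet in zero field. Below a fixed positive temperature, a path that starts from the ordered state and is heated slowly comes within total variation distance $\varepsilon$ of equilibrium in a number of sweeps polynomial in the lattice size and in $1/\varepsilon$. Only single-spin updates are used. The bound follows from a polynomial weak Poincar\'e inequality, which also controls the autocorrelations of single-path simulation.
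\end{abstract}

\end{frontmatter}

\section{Introduction}

The classical Heisenberg model is a basic example of spontaneous breaking of a continuous symmetry, and much of what is known about it comes from Monte Carlo simulation. In the multipath approach \cite{Rakic} one runs many independent Metropolis paths and averages over their final states. The paper \cite{Mali} showed numerically, for linear size $L=10$, that this reproduces single-path thermodynamics. The length of the warm-up was left undetermined, and was judged by comparing ordered and random initial states. Independence of the paths controls the statistical error, but not the bias of a short warm-up.

Rigorous bounds are available at high temperature \cite{BB,AKV,LeakeLi}. The most recent of these covers $T>2$ on the simple cubic lattice, whereas the model orders below $T_c\approx1.44$. At low temperature there are results for the mean-field model \cite{BM,BCR} and for chains \cite{COS}. In \cite{COS}, any polynomial bound on the relaxation time in higher dimensions is described as an open problem. For the Ising model, rapid convergence from a random ground state is known \cite{GS}. That argument uses monotonicity of the dynamics and exponential decay of correlations within a phase. The ordered Heisenberg model has neither property.

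Here we prove a polynomial warm-up bound at all sufficiently low temperatures. We know of no earlier polynomial bound for local dynamics in the ordered phase of this model. The main step is a weak Poincar\'e inequality \cite{RW}. The use of such inequalities for annealing is taken from \cite{HMRW}, and they have recently been applied to discrete spins at low temperature \cite{GaSt,GG}. The work is analytical and no simulations are reported.

\section{Model and simulation}

Let $\Lambda$ be the periodic simple cubic lattice with $N=L^3$ sites, $L$ even. Distances on $\Lambda$ are taken in the maximum norm. For unit spins $S_x=(S_x^1,S_x^2,S_x^3)$, the Hamiltonian and the total spin are
\begin{equation}
H=-\sum_{xy}S_x\cdot S_y,\qquad M=\frac1N\sum_xS_x ,
\end{equation}
where $xy$ runs over nearest-neighbor edges. We put $\beta=1/T$ and write $\mu_\beta$ for the Gibbs measure. In the proof we also use the measure $\mu_{\beta,b}$, which has the extra weight $\exp[b\sum_x(S_x^1+S_x^2+S_x^3)]$. For an observable $f$, let $\|f\|=\sup|f|$ and
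\begin{equation}
D(f)=\sum_x\big\langle\Var(f\mid S_y,\ y\ne x)\big\rangle,\qquad
\cE(f)=\sum_x\big\langle|\nabla_xf|^2\big\rangle .
\end{equation}
For a vector field $\psi$ on $\Lambda$, let $I(\psi)=\sum_{xy}|\psi_x-\psi_y|^2$. The letters $C,c$ denote positive absolute constants that may change from line to line.

A Metropolis update selects a uniformly random site, proposes a uniformly random unit vector, and accepts it with probability $\min(1,e^{-\beta\Delta H})$. A lattice sweep consists of $N$ updates. A \emph{heated path} starts with all spins along the third axis. Its inverse temperature is lowered from $N^{10}$ to $\beta$ in steps of $1/N$, the last step possibly shorter, and $t$ sweeps are made at each value. There are at most $N^{11}$ such stages when $\beta\ge2$. The output is the final state.

We use three known facts.

(F1) \emph{Griffiths--Ginibre inequalities} \cite{Ginibre}. In an Ising or XY ferromagnet with nonnegative fields along one direction, the products of neighboring spins and the spin components along the field have nonnegative means and covariances.

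(F2) \emph{Gaussian domination} \cite{FSS}. Let $G$ be the inverse of minus the lattice Laplacian on mean-zero functions, extended by zero on constants. For every $b$ and every $\rho:\Lambda\to\mathbb R^3$,
\begin{equation}\label{GD}
\big\langle e^{(\rho,S-M)}\big\rangle\le e^{(\rho,G\rho)/2\beta}.
\end{equation}
We also use the standard bounds $|G(x,y)|\le C/(1+|x-y|)$ and, for mean-zero $\psi$, $\|\psi\|_6^2\le CI(\psi)$.

(F3) A single spin satisfies a Poincar\'e inequality uniformly in the field acting on it \cite{ZQM}. Hence $D\le C\cE$.

\section{Results and discussion}

There are absolute constants $\beta_0,L_0,C$ for which the following two statements hold whenever $L\ge L_0$ is even and $\beta_0\le\beta\le N^{10}$.

\begin{theorem}\label{T1}
If $\exp(-L^{1/6})\le\delta\le1/2$, then under $\mu_\beta$ every bounded $f$ satisfies
\begin{equation}\label{WPI}
\Var f\le(L/\delta)^C D(f)+\delta\|f\|^2 .
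\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
If $\exp(-L^{1/7})\le\varepsilon\le1/2$ and $t\ge(L/\varepsilon)^C$, then the law of the output of a heated path is within total variation distance $\varepsilon$ of $\mu_\beta$.
\end{theorem}

The proof has two parts. Lemmas \ref{L1}--\ref{L3} reduce the problem to the reflection of one cluster of spins that point against the magnetization. Such clusters reach a diameter $R$ of order $\ln L$ or more. Reflecting one site by site may cost $e^{C\beta R^2}$, which is not polynomial in $L$. Lemma \ref{L5} lowers this cost by first cutting the cluster with a slowly varying rotation.

Until the field is removed we work under $\mu_{\beta,b}$ with
\begin{equation}
b=\frac{h}{\sqrt3\,N},\qquad 2\le h\le L^{1/5}.
\end{equation}

\paragraph{Reduction to signs}
Let $\Var_a$ be the variance over the signs of $(S^a_x)_{x\in\Lambda}$, given their moduli and the other two components. The next lemma combines the monotonicity behind the FKG property of \cite{CC} with a Ward identity of the kind used in \cite{AS}.

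\begin{lemma}\label{L1}
For smooth $f$, $\ \Var f\le N^C\big[\cE(f)+\sum_{a=1}^3\langle\Var_af\rangle\big]$.
\end{lemma}

\begin{proof}
Consider the same model with $d\in\{2,3\}$ components, spin lengths $r_x\in(0,1]$ and field $b(1,\dots,1)$. Write a spin as $(s_x,\bm p_x)\in\mathbb R\times\mathbb R^{d-1}$. The field on $\bm p_x$ has strength $b'=b\sqrt{d-1}\ge b$, and $p_x$ denotes the component along it. Put $u_x=s_x^2$. Given $u$, the fields $s$ and $\bm p$ are independent ferromagnets. The density of $u$, relative to its law for uniform spins, is the product of their partition functions,
\[
\varrho(u)=Z_1\big(\sqrt u\big)\,Z_{d-1}\big(\sqrt{r^2-u}\big),
\]
where the arguments are the spin lengths. With $\partial_x=\partial/\partial u_x$, (F1) gives $\partial_x\partial_y\ln\varrho\ge0$ for $x\ne y$.

A smooth function of the spins that depends only on $u$ is smooth on the closed box $\prod_x[0,r_x^2]$, by Whitney's theorem on even functions. On such functions the Langevin generator for the weight $\varrho$ is
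\[
\cL=\sum_x\Big[a_x\partial_x^2+\big(2-2du_x/r_x^2+a_x\partial_x\ln\varrho\big)\partial_x\Big],\qquad a_x=4u_x(1-u_x/r_x^2).
\]
Let $g_t=e^{t\cL}g$. Its derivatives $v_y=\partial_yg_t$ satisfy
\[
\dot v_y=(\cL+a_y'\partial_y+c_y)v_y+\sum_{x\ne y}a_x(\partial_x\partial_y\ln\varrho)\,v_x
\]
with bounded functions $c_y$. The off-diagonal coefficients are nonnegative. On each face of the box the corresponding $a_x$ vanishes and the drift points inward. The maximum principle therefore shows that $g_t$ is increasing in every coordinate if $g$ is.

Put $X_x=\langle s_x\mid u\rangle$, $Y_x=\langle p_x\mid u\rangle$ and $\Theta=\sum_x(b'X_x-bY_x)$. Integration by parts along the global rotation $\sum_x(p_x\partial_{s_x}-s_x\partial_{p_x})$ gives
\begin{equation}\label{Ward}
\langle g\Theta\rangle=2\sum_x\langle X_xY_x\,\partial_xg\rangle .
\end{equation}
By (F1), $X_x/\sqrt{u_x}$ is increasing in $u$ and $Y_x/\sqrt{r_x^2-u_x}$ is decreasing. Both lie in $[0,1]$. Thus
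\[
a_x\partial_x\Theta\ge\frac{2b}{r_x^2}\big[(r_x^2-u_x)X_x+u_xY_x\big]
\ge\frac{2bX_xY_x}{r_x^2}\Big[\sqrt{r_x^2-u_x}+\sqrt{u_x}\Big]\ge2bX_xY_x .
\]
For increasing $g$ it follows that
\[
\frac{d}{dt}\langle g_t\Theta\rangle=-\sum_x\langle a_x\,\partial_x\Theta\,\partial_xg_t\rangle\le-b\langle g_t\Theta\rangle .
\]
Comparison with uncoupled spins shows that $X_xY_x/a_x$ is bounded away from zero. So (\ref{Ward}) gives $\sum_x\langle a_x|\partial_xg_t|\rangle=O(e^{-bt})$. Every smooth $g$ is a difference of increasing functions, so this also holds for eigenfunctions. Hence $\cL$ has spectral gap at least $b$, that is, $\Var g\le\cE(g)/b$.

Apply this to $g=\langle f\mid u\rangle$. Let $\partial$ be the unit derivative along the meridian of one spin, and let $e^{-\mathcal H}$ be the Boltzmann weight. Then $\partial g=\langle\partial f\mid u\rangle-\Cov(f,\partial\mathcal H\mid u)$, and $|\partial\mathcal H|\le8\beta$. Consequently
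\[
\Var f\le\frac2b\,\cE(f)+\Big(1+\frac{128N\beta^2}{b}\Big)\langle\Var(f\mid u)\rangle .
\]
Use this first with $d=3$ and $s=S^3$, and then with $d=2$ for the law of $(S^1,S^2)$ given $S^3$. Each time, split $\Var(f\mid u)$ between the two independent factors. Since $b\ge1/N$ and $\beta\le N^{10}$, the lemma follows.
\end{proof}

To return from $\cE$ to $D$ we use Bochner's identity. A comparison of this type by isoperimetry is given in \cite{GDK}.

\begin{lemma}\label{L2}
For any $b\ge0$, suppose that $\Var f\le K\cE(f)+\delta\|f\|^2$ for all smooth $f$. Then $\Var f\le2(1+12\beta K)D(f)+2\delta\|f\|^2$ for all bounded $f$.
\end{lemma}

\begin{proof}
Now let $\cL=\sum_x\cL_x$ be the Langevin generator of the Gibbs measure itself. For $x\ne y$, integration by parts gives
\[
\langle\cL_xg\,\cL_yg\rangle=\langle|\nabla_x\nabla_yg|^2\rangle-\beta\,\mathbf 1_{\{xy\text{ is an edge}\}}\langle\nabla_xg\cdot\nabla_yg\rangle .
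\]
Hence $\sum_x\langle(\cL_xg)^2\rangle\le\langle(\cL g)^2\rangle+6\beta\cE(g)$.

For smooth $f$ take $g=\int_0^{2K}e^{t\cL}(f-\langle f\rangle)\,dt$. The spectral theorem gives $\langle(\cL g)^2\rangle\le\Var f$, $\cE(g)\le2K\Var f$ and $K\cE(e^{K\cL}f)\le\frac14\Var f$. Since $\cL_xg$ has mean zero given the spins other than $S_x$,
\[
\Var f-\Var(e^{K\cL}f)=-\sum_x\langle f\cL_xg\rangle\le\big[(1+12\beta K)D(f)\Var f\big]^{1/2}
\le\tfrac14\Var f+(1+12\beta K)D(f).
\]
Apply the hypothesis to $e^{K\cL}f$ and rearrange. Bounded $f$ follow by smoothing.
\end{proof}

\paragraph{Reduction to one cluster}
From now on $s_x=S_x^3$. Given $S$, open each edge independently with probability $(1-e^{-2\beta s_xs_y})_+$, as in \cite{ES,Wolff}. The joint law $P$ of $S$ and the set $\omega$ of open edges has density proportional to
\[
\exp\Big[\beta\sum_{xy}\big(S_x^1S_y^1+S_x^2S_y^2-|s_xs_y|\big)+b\sum_{x,a}S_x^a\Big]\prod_{xy\in\omega}\big(e^{2\beta s_xs_y}-1\big)_+ .
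\]
The sign of $s$ is constant on each cluster of $\omega$. To \emph{flip} a cluster is to reverse this sign. Flipping a negative cluster does not decrease the density, and closing an edge decreases it by at most a factor $e^{2\beta}$.

Let $\cC_x$ be the cluster of $x$, and let $\Delta_xf$ be the change in $f$ when $\cC_x$ is flipped. The following is the argument of Guo and Jerrum \cite{GJ,FGW}, included to show that it is uniform in the couplings.

\begin{lemma}\label{L3}
$\langle\Var_3f\rangle\le CN^5\max_x\Ex[(\Delta_xf)^2;\ s_x<0]$.
\end{lemma}

\begin{proof}
Fix everything but the signs. They form an Ising ferromagnet with couplings $J_e$, where the field is represented by edges to an extra vertex of sign $+$. Its bond configuration has the law of $\gamma\cup\lambda$. Here $\gamma$ is an even subgraph with weight $w(\gamma)=\prod_{e\in\gamma}\tanh J_e$ and normalization $Z$, and $\lambda$ contains each edge independently with probability $\tanh J_e$ \cite{GrJa}.

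Take an independent copy $(\gamma',\lambda')$. Change $\gamma$ into $\gamma'$ edge by edge, along Euler tours of the components of $\gamma\triangle\gamma'$ chosen as a function of that set. Then change $\lambda$ into $\lambda'$ in a fixed order. This takes at most $8N$ steps.

After step $i$, the graphs $\gamma_i$ and $\gamma_i\triangle\gamma\triangle\gamma'$ have the same odd vertices, at most two in number. They determine $(\gamma,\gamma')$ and have the same product of weights. Two-point functions are at most one, so each value of $\gamma_i$ has probability at most $w(\gamma_i)/Z$. A graph has no more subgraphs with prescribed odd vertices than even subgraphs. The law of each intermediate bond configuration is therefore at most $N^2$ times the equilibrium law.

Put $F(\omega)=\Ex[f\mid\omega]$. Opening an edge conditions the signs on an event of probability at least $1/2$, so $(F(\omega\cup e)-F(\omega))^2\le\Var(f\mid\omega)$. Summing along the path gives $\Var F\le CN^4\,\Ex\Var(f\mid\omega)$. Given $\omega$, the clusters not attached to the extra vertex have independent uniform signs. The Efron--Stein inequality completes the proof.
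\end{proof}

\paragraph{Typical configurations}
Fix $\eta=10^{-3}$. We use the binary trees familiar from percolation with long-range correlations \cite{RS,Rath}. A $0$-tree is a site. A $(j+1)$-tree is a set of diameter at most $4^{j+1}$ that is the union of two $j$-trees at distance at least $2\cdot4^j$.

Every connected set of diameter at least $4^j$ contains a $j$-tree. For the induction step, pass to a connected subset of diameter exactly $4^{j+1}$, and grow connected subsets of diameter $4^j$ from two extreme points. A $j$-tree has $m=2^j$ sites. The number $t_j$ of $j$-trees through a given site satisfies $t_{j+1}\le C4^{3j}t_j^2$, so $t_j\le C^m$.

An \emph{elementary charge} is a field $v$ supported on a $j$-tree whose values are zero or signed coordinate vectors. The bound on $G$ gives $(v,Gv)\le C_1m$. If $|S_x-M|>\eta$ on a whole $j$-tree, then $(v,S-M)>\eta m/2$ for some such $v$. For large $\beta_0$, (\ref{GD}) and a union bound give
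\begin{equation}\label{tree}
P\big(\{x:|S_x-M|>\eta\}\text{ contains a $j$-tree}\big)\le Ne^{-c_1\beta2^j},
\end{equation}
where we may take $c_1\le1/2$. If $|M|<0.99$, the set in (\ref{tree}) is all of $\Lambda$. So for every $b$, including $b=0$,
\begin{equation}\label{size}
P(|M|<0.99)\le Ne^{-\sqrt L}.
\end{equation}
Given $S$ up to a global rotation, the direction of $M$ has density proportional to $e^{h|M|\cos\theta}$, with $\theta$ measured from $(1,1,1)$. If $|M|\ge0.99$ and $\cos\theta\ge0.9$, then $M^3\ge0.15$. Hence
\begin{equation}\label{align}
P(M^3<0.15)\le Ne^{-\sqrt L}+e^{-0.09h}.
\end{equation}

Next we approximate configurations by members of a small family, using a greedy procedure like matching pursuit \cite{MZ}. Let $E\ge E_0$, where $E_0$ is a large absolute constant, and let $W$ be a cube with $|W|\le CE^6$. Choose $\ell_0=4^j\in(E^{1/10}/4,\,E^{1/10}]$ and put $m=2^j$, so that $\ln|W|\le m$. Call a subset of $W$ \emph{sparse} if it contains fewer than $m/4$ sites of every $j$-tree in $W$. A union of four sparse sets contains no connected set of diameter $\ell_0$ or more.

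\begin{lemma}\label{L4}
For each $E'\ge1$ there is a family $\cF(E')$ of at most $e^{CE'}$ fields, with values in $\mathbb R^3$ or $\mathbb R^4$, such that the following hold.

(a) Each member is of the form $G\rho$ with $I(G\rho)+\sum_x|\rho_x|\le CE'$.

(b) Except with probability $e^{-\beta E}$, the field $S-M$ is within $\eta$ of some member of $\cF(E)$ on $W$ outside a sparse set.

(c) Every mean-zero field $\psi$ with $I(\psi)\le E'$ is within $\eta$ of some member of $\cF(E')$ on $W$ outside a sparse set.
\end{lemma}

\begin{proof}
For a sum $\rho$ of $n$ elementary charges in $W$, put $[\rho]=nm+(\rho,G\rho)$. Let $\tau=\eta/(4+4C_1)$, and let $\cF(E')$ consist of the fields $\tau G\rho$ with $[\rho]\le8E'/\tau^2$. There are at most $C^{nm}$ sequences of $n$ charges. This gives the cardinality bound and (a).

Suppose that a field $\psi$ satisfies, for all such sums,
\begin{equation}\label{reg}
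(\rho,\psi)\le A+\tau[\rho]/4 .
\end{equation}
Start with $\rho_0=0$. If the set where $|\psi-\tau G\rho_{n-1}|>\eta$ is not sparse, there is an elementary charge $v_n$ with $(v_n,\psi-\tau G\rho_{n-1})>\eta m/8$. Put $\rho_n=\rho_{n-1}+v_n$. Adding these inequalities gives
\[
(\rho_n,\psi)>\frac{\eta nm}8+\frac\tau2\big[(\rho_n,G\rho_n)-C_1nm\big]=\frac\tau2[\rho_n].
\]
By (\ref{reg}), the procedure stops with $[\rho_n]\le4A/\tau$.

In case (c), (\ref{reg}) holds with $A=E'/\tau$ by the Cauchy--Schwarz inequality. In case (b), take $A=2E/\tau$ and apply (\ref{GD}) to $\beta\tau\rho/2$. A given $\rho$ violates (\ref{reg}) with probability at most $\exp(-\beta E-\beta\tau^2nm/8)$. For large $\beta_0$ these probabilities sum to at most $e^{-\beta E}$.
\end{proof}

\paragraph{Cutting a cluster}
Define
\[
V(R,\alpha)=\max_x\Ex\big[(\Delta_xf)^2;\ s_x<0,\ \diam\cC_x\le R,\ M^3\ge\alpha\big].
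\]

\begin{lemma}\label{L5}
Let $E\ge E_0$ and $\alpha\ge1/8$, and let $\ell\in[E^{1/3},E]$ be a power of two. Suppose that either (i) $R=2\ell$, or (ii) $\ell=E$ and $R=E^2$. Suppose also that $20R+1\le\sqrt L$. Then, with $\kappa=E^{7/8}\ell^{1/8}$,
\begin{equation}\label{step}
V(R,\alpha)\le e^{C_2\beta\kappa}\big[V(\ell,\alpha-2L^{-3/2})+D(f)\big]+Ce^{-\beta E}\|f\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ and work on the event that defines $V(R,\alpha)$. Let $S'$ be $S$ with $\cC_x$ flipped. On this event the law of $(S',\omega)$ is at most $P$, so probability bounds for $S$ also apply to $S'$.

Let $B_r$ be the cube of radius $r$ about $x$, and take $W=B_{10R}$. Then $|W|\le L^{3/2}$. Put $k=E^{3/4}\ell^{1/4}$, so that $\ell\le k\le\kappa\le E$ and $\kappa^2=kE$. Fixed powers of $|W|$ are at most $e^{C\kappa}$.

Let $\zeta_i$ equal $1$ on $B_{iR}$, vanish outside $B_{(i+1)R}$, and be linear in the distance from $x$ in between. By the H\"older and Sobolev inequalities, $I(\zeta_i\psi)\le CI(\psi)$ for mean-zero $\psi$.

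\emph{Step 1: approximating the two configurations.}
Discard an event of probability $2e^{-\beta E}$. Lemma \ref{L4}(b) then provides $\psi,\psi'\in\cF(E)$ for $S$ and $S'$. With $M=M(S)$, set
\[
v=M+\zeta_6\psi,\qquad v'=M+\zeta_2\psi'+(\zeta_6-\zeta_2)\psi .
\]
On $B_{6R}$, outside two sparse sets, $|S-v|\le3\eta$ and $|S'-v'|\le3\eta$. We have $v=v'$ outside $B_{3R}$, and $I(v),I(v')\le CE$. By the Sobolev inequality, each of $v,v'$ differs from $M$ by more than $\eta$ at no more than $C\min(R^3,E^3)\le C\ell^3$ sites.

\emph{Step 2: rotations on a grid.}
We represent rotations by unit quaternions in $\mathbb R^4$. For $p\in\mathbb R^3$, let $q(p)$ be the quaternion with positive real part of the smallest rotation that takes $p$ into the cone $\{p^3\ge|p|/10\}$. On the negative third half-axis any such rotation is chosen. Then $q=1$ on the cone, and $|\nabla q|\le C/r$ at distance $r$ from that half-axis.

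Let $z$ be uniform in the ball $|z|\le\eta$. Since $q$ is bounded and $r^{-3/2}$ is integrable near a line,
\[
\Ex_z|q(p-z)-q(p'-z)|^2\le C|p-p'|^{3/2}.
\]
The field $F=q(v-z)-1$ vanishes wherever $|v-M|\le\eta$, because $M^3\ge1/8$. H\"older's inequality thus gives
\[
\Ex_z\|F(\cdot+y)-F\|_2^2\le C(|y|^2E)^{3/4}(\ell^3)^{1/4}.
\]
For $w=1,2,4,\dots,\ell$, let $F_w$ be the average of the translates of $F$ by $\{0,\dots,w-1\}^3$. Both $F_w-F$ and $w\nabla F_w$ are averages of such differences, so
\begin{equation}\label{scale}
\Ex_z\big[I(F_w)+w^{-2}\|F_w-F\|_2^2\big]\le Ck(\ell/w)^{1/2}.
\end{equation}

Let $\Gamma$ be a uniformly shifted grid of coordinate planes in $W$, with spacing $\ell$ in all three directions. Put $\chi_w=\big(1-(\dist(\cdot,\Gamma)-\ell_0)_+/w\big)_+$ and
\[
\xi=F_\ell+\sum_{w<\ell}\chi_w(F_w-F_{2w}).
\]
Then $\xi=F$ within distance $\ell_0$ of $\Gamma$. Also $\xi$ is supported in $B_{8R}$, and $|\xi|\le2$ because it is a pointwise convex combination of the $F_w$.

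An edge meets the support of $\chi_w$ with probability at most $C(w+\ell_0)/\ell$, and $\ell_0\le\sqrt\ell$. So (\ref{scale}) gives
\[
\Ex\,I\big(\chi_w(F_w-F_{2w})\big)\le Ck\big[(w/\ell)^{1/2}+w^{-1/2}\big].
\]
The square roots of these bounds sum to at most $C\sqrt k$. Define $\xi'$ from $v'$ in the same way. We can then fix $z$ and $\Gamma$ so that $I(\xi)+I(\xi')\le Ck$.

The means of $\xi,\xi'$ are at most $2L^{-3/2}\le\eta$ in norm. By Lemma \ref{L4}(c) there are $\phi,\phi'\in\cF(Ck)$ within $2\eta$ of $\xi,\xi'$ outside two further sparse sets. Let $\mathcal B$ be the union of the four sparse sets.

The \emph{label} of the configuration is $(\Gamma,\phi,\phi')$, together with $(\psi,\psi')$ in case (ii). There are at most $e^{C\kappa}$ labels, since $\kappa=E$ in case (ii).

\emph{Step 3: paths of rotations.}
Consider the $\mathbb R^4$-valued fields
\[
U=1+\zeta_6\phi,\qquad U'=1+\zeta_6\phi',\qquad U_0=1+(\zeta_6-\zeta_2)\phi ,
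\]
and the four segments $[1,U]$, $[U,U_0]$, $[1,U']$, $[U',U_0]$. Following \cite{HKL}, project their values onto the unit sphere along rays from a point $z'\in\mathbb R^4$ with $|z'|\le\eta$.

This multiplies the difference across an edge at $y$ by at most $C/d_y$, where $d_y$ is the distance from $z'$ to the four segments traced at $y$. A segment has codimension three, so $d_y^{-2}$ has a bounded average over $z'$. For a suitable $z'$, depending only on the label, all projected fields $g$ therefore satisfy $I(g)\le Ck$.

Along a segment each $g_y$ moves on a circular arc of length at most $2\pi$. Divide the motion into at most $C|W|$ steps, each of total displacement at most one, and perform each step one site at a time. We obtain four sequences of at most $C|W|^2$ rotation fields, determined by the label. Consecutive fields differ at one site, each has $I(g)\le Ck$, and $g=1$ outside $W$.

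The first two sequences will act on $S$, by $(gS)_y=g_yS_y$, and the last two on $S'$. Let $g_1,g_1',g_0$ be the projections of $U,U',U_0$. Note that $g_0=1$ on $B_{2R}$.

\emph{Step 4: the cost of rotating.}
Expanding the relative rotation across each edge gives
\[
H(gS)-H(S)\le\sum_{yy'}A_{yy'}\cdot(S_y\times S_{y'})+CI(g),\qquad\sum_{yy'}|A_{yy'}|^2\le CI(g),
\]
where $A$ depends only on $g$.

Given the component $S^a$, the other two form an XY ferromagnet with couplings $J\le\beta$. For real $A$ we have
\[
J(\cos\varphi+A\sin\varphi)\le J\cos(\varphi-\arctan A)+\beta A^2/2 .
\]
Phase shifts do not increase the XY partition function, because its Fourier expansion has nonnegative terms. Hence
\[
\Big\langle\exp\Big[\beta\sum_{yy'}A^a_{yy'}(S_y\times S_{y'})^a\Big]\Big\rangle\le\exp\Big[\frac\beta2\sum_{yy'}(A^a_{yy'})^2\Big].
\]
The linear term therefore exceeds $C'\kappa$ with probability at most $3e^{-cC'^2\beta E}$. Choose $C'$ large and take a union bound over all labels and all $g$. After discarding probability $Ce^{-\beta E}$, every $g$ raises the energies of $S$ and $S'$ by at most $C\kappa$. The field term changes by at most $Cb|W|\le1$.

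\emph{Step 5: the position of negative clusters.}
Choose, as a function of $\Gamma$, a box $Q$ with faces in $\Gamma$ and $B_{4R}\subset Q\subset B_{5R}$. In case (i) let $\Sigma=\Gamma\cap Q$. In case (ii) let $\Sigma$ consist of the sites of $\Gamma\cap Q$ within distance $\ell_0$ of a site where one of $|\psi|,|\psi'|,|\phi|,|\phi'|$ exceeds $\eta$. In both cases the label determines $\Sigma$, and
\begin{equation}\label{wall}
|\Sigma|\le C\ell^2 .
\end{equation}

This is clear in case (i). In case (ii), let $\nu$ be the sum of the moduli of the four charges from Lemma \ref{L4}(a). It has mass at most $CE$, and its support has at most $CE$ sites. At most $CE\ell_0^3\le CE^2$ sites lie within $2\ell_0$ of this support. Every other $y\in\Sigma$ satisfies $\sum_{y'}\nu_{y'}/(1+|y-y'|)\ge c$. For large $C'$, at least $c/2$ of this sum comes from $|y-y'|\le C'E$. These truncated sums add up to at most $CE^2$ over $y\in\Gamma$, because $\Gamma$ has spacing $E$. This proves (\ref{wall}).

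Call a cluster \emph{small} if its diameter is less than $\ell_0$. For any bond configuration compatible with $gS$, we claim:
\begin{itemize}
\item[(A)] if $g=g_1$, every negative cluster that meets $\Gamma\cap Q$ is small;
\item[(B)] if $g$ lies between $g_1$ and $g_0$, every negative cluster that meets $Q$ is small, or else lies in $Q$ and meets $\Gamma$ only in $\Sigma$.
\end{itemize}
The same holds for $gS'$, with $g_1'$ in place of $g_1$.

To see this, let $y\in B_{6R}\setminus\mathcal B$. Suppose the field that is projected to $g_y$ is within $2\eta$ of $q(v_y-z)$. Then $g_y$ is within $5\eta$ of that quaternion, and
\[
(g_yS_y)^3\ge(1-4\eta)/10-4\eta-10\eta>0 .
\]
For $g_1$ this applies within distance $\ell_0$ of $\Gamma\cap Q$. For the whole segment it applies within distance $\ell_0$ of the faces of $Q$, where $U=U_0$. The argument for $S'$ is the same, since $v=v'$ near those faces and both $U'$ and $U_0$ are within $2\eta$ of $q(v-z)$ there. In case (ii), within distance $\ell_0$ of $(\Gamma\cap Q)\setminus\Sigma$, the spin is within $3\eta$ of $M$ and $g_y$ is within $5\eta$ of $1$. The third component is then at least $1/8-13\eta>0$.

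So in each of these neighborhoods all negative sites belong to $\mathcal B$. Since $\mathcal B$ contains no connected set of diameter $\ell_0$, (A) and (B) follow.

\emph{Step 6: two comparison rules.}
Fix a label, and let $\mathcal A$ be the part of the remaining event on which it occurs. Call a random configuration \emph{tame} if its spins agree with $S$ outside $W$ and its law on $\mathcal A$ is at most $e^{C\beta\kappa}P$. For a configuration without bonds, the spin marginal is meant. A tame configuration has $M^3\ge\alpha-2L^{-3/2}$.

Write $X\approx X'$ if
\[
\Ex\big[(f(X)-f(X'))^2;\ \mathcal A\big]\le e^{C\beta\kappa}\big[V(\ell,\alpha-2L^{-3/2})+D(f)\big].
\]
Chaining $e^{C\kappa}$ such relations, or summing over $e^{C\kappa}$ cases, changes only $C$.

The first rule is that $X\approx X'$ if both are tame and their spins differ only at one given site $y$. Indeed, the conditional mean of $f$ given the other spins has the same value at $X$ and $X'$. Subtracting it gives the bound $4e^{C\beta\kappa}D(f)$.

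Call a cluster \emph{heavy} if it has more than $\ell$ sites in $\Sigma$, and \emph{light} otherwise. Small clusters are light, since $\ell_0^3\le\ell$.

The second rule concerns a tame $X$ and a light negative cluster that meets $Q$ and satisfies the alternative in (B). If $X'$ is obtained by flipping this cluster, then $X'$ is tame and $X\approx X'$. To prove it, fix a site $y$ of the cluster, at the price of $|W|$ cases. For a small cluster the claim follows from the definition of $V$.

Otherwise, close all edges at the sites of the cluster that lie in $\Sigma$. This leaves at most $7\ell$ pieces, each of diameter less than $\ell$. Flip them one at a time. The density falls by at most $e^{12\beta\ell}$. Moreover, $X$ can be recovered from any intermediate configuration, the site $y$ and $6\ell$ bits. One explores the cluster from $y$ and reads, at each site of $\Sigma$, which of its edges were open. So every intermediate configuration is tame, and each flip is controlled by $V(\ell,\cdot)$.

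\emph{Step 7: following the paths.}
Keep $\omega$ on the edges inside $B_{2R}$, and sample the other edges afresh given $g_0S$. Call the result $\omega_0$. The new edges do not touch $\cC_x$, so they have the same conditional law given $g_0S'$. The configurations $X_0=(g_0S,\omega_0)$ and $X_0'=(g_0S',\omega_0)$ differ exactly by the flip of $\cC_x$.

Move $X_0$ along the sequence from $g_0$ to $g_1$. After each single-site change, resample the six edges at that site. At every stage, each edge has last been sampled with the current values of its end spins. By Step 4, all the resulting configurations are tame. Do the same for $X_0'$.

Let $\Phi$ flip all heavy negative clusters. By (\ref{wall}), any bond configuration has at most $C\ell$ heavy clusters. Thus $\Phi$ is at most $2^{C\ell}$-to-one, and it does not decrease the density. By (B), it acts only inside $Q$ along our paths. It therefore preserves tameness there.

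Let $X,\tilde X$ be consecutive configurations, differing at $y$. Let $X^\circ,\tilde X^\circ$ be obtained by closing the six edges at $y$. These are tame and have the same bonds. The spins of $\Phi(X^\circ)$ and $\Phi(\tilde X^\circ)$ differ only at $y$, so the first rule applies to them.

The spins of $\Phi(X)$ and $\Phi(X^\circ)$ agree unless the cluster of $y$ in $X$ is heavy and negative. In that case they differ by the flips of its light pieces, of which there are at most seven. By (B), the second rule applies to each piece. The same holds for $\tilde X$, and hence $\Phi(X)\approx\Phi(\tilde X)$.

At $g_1$ and $g_1'$ the map $\Phi$ changes nothing, by (A). At $g_0$, either $\cC_x$ is heavy and $\Phi(X_0)=\Phi(X_0')$, or it is light and the second rule applies. Finally, the first rule applies along the sequences from $1$ to $g_1$ and from $1$ to $g_1'$. Altogether,
\[
S\approx g_1S\approx\Phi(X_0)\approx\Phi(X_0')\approx g_1'S'\approx S' .
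\]
Summing over labels and restoring the discarded events gives (\ref{step}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
At the smallest scale we use
\begin{equation}\label{base}
V(\ell,\alpha)\le e^{C\beta\ell^2}D(f).
\end{equation}
To obtain it, reverse the signs of $\cC_x$ in the lexicographic order of $B_\ell$. At each stage, close the edges of $\cC_x$ that join treated to untreated sites. They lie in a fixed set of at most $C\ell^2$ edges, so each intermediate law is at most $e^{C\beta\ell^2}P$. The argument for the first rule now gives (\ref{base}).

We next show that
\begin{equation}\label{flip}
\max_x\Ex[(\Delta_xf)^2;\ s_x<0]\le e^{Ch}D(f)+CNe^{-0.09h}\|f\|^2 .
\end{equation}
When $M^3\ge0.15$, every negative site has $|S_x-M|>\eta$. If $c_1\beta\ge h$, then (\ref{flip}) follows from (\ref{align}) and from (\ref{tree}) with $j=0$.

Otherwise let $E_1$ be the least power of two that is at least $\max(E_0,h/(c_1\beta))$. Then $\beta E_1\le Ch$. By (\ref{tree}) and (\ref{align}), it suffices to bound $V(E_1^2,0.15)$. Apply Lemma \ref{L5} repeatedly with
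\[
\ell_i=2^{1-i}E_1,\qquad\kappa_i=E_i^{7/8}\ell_i^{1/8},\qquad E_{i+1}=E_i+C_2\kappa_i .
\]
Use case (ii) for $i=1$ and case (i) afterwards, and stop as soon as $\ell_i\le\sqrt{E_1}$.

Since $\kappa_i\le2^{(1-i)/8}E_i$, all $E_i$ are at most $CE_1$. So $\ell_i\ge E_i^{1/3}$ throughout if $E_0$ is large. For large $L$ the condition on $R$ holds, because $E_1\le CL^{1/5}$, and $\alpha$ stays above $1/8$.

The factors accumulated before step $i$ multiply to $e^{\beta(E_i-E_1)}$. Each error term therefore contributes $Ce^{-\beta E_1}\|f\|^2$, and there are at most $C\ln E_1$ of them. With (\ref{base}) we get
\[
V(E_1^2,0.15)\le e^{C\beta E_1}D(f)+Ce^{-h}\|f\|^2 ,
\]
which proves (\ref{flip}).

The measure $\mu_{\beta,b}$ is symmetric in the three components. Lemmas \ref{L1} and \ref{L3}, together with (\ref{flip}) and (F3), give
\begin{equation}\label{field}
\Var f\le N^C\big[e^{Ch}\cE(f)+e^{-0.09h}\|f\|^2\big].
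\end{equation}

It remains to remove the field. Let $\bar\mu$ be the average of $\mu_{\beta,b}$ over global rotations $O$. By the Poincar\'e inequality on $SO(3)$, the variance of $O\mapsto\mu_{\beta,b}(f\circ O)$ is at most $CN\cE_{\bar\mu}(f)$. Hence $\bar\mu$ also satisfies (\ref{field}). Its density is
\[
\frac{d\bar\mu}{d\mu_\beta}=\frac1Z\,\frac{\sinh(h|M|)}{h|M|},\qquad1\le Z\le e^h .
\]
This is at most $e^h$ everywhere, and at least $e^{-0.01h}/(3h)$ when $|M|\ge0.99$. Using (\ref{size}),
\begin{align*}
\Var_{\mu_\beta}f&\le3he^{0.01h}\Var_{\bar\mu}f+4Ne^{-\sqrt L}\|f\|^2\\
&\le N^Ce^{Ch}\cE_{\mu_\beta}(f)+\big(N^Ce^{-0.08h}+4Ne^{-\sqrt L}\big)\|f\|^2 .
\end{align*}
Take $h=C'\ln(L/\delta)$ with $C'$ large. For large $L$ this is at most $L^{1/5}$, and the last bracket is at most $\delta/2$. Lemma \ref{L2} gives (\ref{WPI}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The conditional density of one spin, relative to the uniform law, is at most $1/a$, where $a=1/(1+12\beta)$. A Metropolis update at a site therefore accepts with probability at least $a$. It is also a mixture of a heat-bath update, with weight $a$, and another reversible kernel.

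Let $\mathsf P$ be the kernel of one random update. Then $\langle f(1-\mathsf P)f\rangle\ge aD(f)/N$ and $1+\mathsf P\ge a$, so $\Var f-\Var\mathsf Pf\ge a^2D(f)/N$. If $\Var f\le KD(f)+\delta\|f\|^2$ for all $f$, with $K\ge1$, iteration gives
\begin{equation}\label{decay}
\Var(\mathsf P^{Nt}f)\le\big(e^{-a^2t/K}+\delta\big)\|f\|^2 .
\end{equation}

Consider any stage after the first. The density $f$ of the preceding Gibbs measure relative to the current one is at most $e^6$. Apply (\ref{decay}) and Theorem \ref{T1} with $\delta=(\varepsilon/N^{12})^2$. The stage carries the preceding Gibbs measure to within total variation distance $C\varepsilon/N^{12}$ of the current one. Markov kernels contract this distance, so these errors add up to at most $\varepsilon/2$.

In the first stage $\beta=N^{10}$, and we need a much smaller $\delta$. Condition one spin to equal $e_3$. Let $w_y\in\mathbb R^2$ be the horizontal part of $S_y$, and put $z_y=\sqrt{1-|w_y|^2}$. On the event that all spins are in the upper hemisphere with $|w_y|\le N^{-2}$, the field $w$ has density proportional to
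\[
\exp\Big[-\frac\beta2I(w)-\frac\beta2I(z)-\sum_y\ln z_y\Big]
\]
on a convex set. Since $I(w)\ge N^{-2}\|w\|_2^2$, the Hessian of minus the exponent is at least $\beta(N^{-2}-CN^{-4})-C\ge1$. The Brascamp--Lieb inequality \cite{BL} gives a bounded Poincar\'e constant on this event.

Outside the event, $I(S)\ge N^{-5}$. This has probability at most $(C\beta)^Ne^{-N^5/2}$. Averaging over global rotations as above, we obtain $\Var f\le CN\cE(f)+e^{-N^2}\|f\|^2$. By Lemma \ref{L2}, (\ref{decay}) holds with $K=N^C$ and $\delta=2e^{-N^2}$.

Now start from the ordered state, of energy $H_0$, and fix the sequence of updated sites. Let $\upsilon$ be the uniform law on the sphere. By detailed balance and induction, after $n_y$ updates at each site $y$ the law is at most
\[
e^{-\beta(H-H_0)}\prod_y\Big[(1-a)^{n_y}\delta_{e_3}+\frac{1-(1-a)^{n_y}}{a}\,\upsilon\Big].
\]
Its absolutely continuous part therefore has density at most $a^{-N}\le e^{CN\ln N}$ relative to the Gibbs measure. After $t/2$ sweeps the singular part has mass at most $Ne^{-at/2}$, since it requires a site that has never moved. Apply (\ref{decay}) to the density for the other $t/2$ sweeps. The error of the first stage is then at most $\varepsilon/2$.
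\end{proof}

Theorem \ref{T2} gives an error bound that includes the warm-up bias. Let $A$ take values in $[0,1]$, and let $A_1,\dots,A_{\mathcal N}$ be its values on $\mathcal N$ independent heated paths. By Hoeffding's inequality, with probability at least $1-2e^{-2\mathcal N\varepsilon^2}$,
\begin{equation}
\Big|\frac1{\mathcal N}\sum_{i=1}^{\mathcal N}A_i-\langle A\rangle\Big|\le2\varepsilon .
\end{equation}
This applies to the first two moments of $|M|$ and of the rescaled energy. The magnetization, energy, susceptibility and heat capacity are thus obtained to any inverse-polynomial accuracy in polynomial time.

For a single path in equilibrium, the left side of (\ref{decay}) is the autocovariance of $f$ at a lag of $2t$ sweeps. It is at most $2\delta\|f\|^2$ once $t\ge(L/\delta)^C$. So the two approaches compared in \cite{Mali} provably agree on a polynomial time scale at low temperature, when both begin with the heating above. A power of $L$ in (\ref{WPI}) cannot be avoided, since the component $f=M^3$ has $\Var f\ge0.3$ and $D(f)\le1/N$.

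The constants $\beta_0$, $L_0$ and $C$ have not been optimized, and the theorems do not certify the particular runs of \cite{Mali}. They concern a heated ordered start. They give no bound for a sudden quench, for the worst initial state considered in \cite{COS}, or near $T_c$.

\end{document}
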